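\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator*{\E}{\mathbb{E}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\poly}{poly}
\newcommand{\AC}{\mathsf{AC}}
\newcommand{\zo}{\{0,1\}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\title{Pseudorandomness for Read-$k$ Formulas and Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an explicit pseudorandom generator for oblivious branching programs that read each of their $n$ inputs at most $k$ times, in an arbitrary and unknown order. For polynomial width and inverse-polynomial error, its seed length is $O(\log^{k+2}n)$ for every constant $k$, and $n^{o(1)}$ for every $k=o(\log n)$. The earlier bounds we know of are polynomial in $n$, already for $k=2$ and a known order. As a consequence, read-$k$ formulas of arbitrary depth are fooled with polylogarithmic seed length.

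For read-$k$, depth-$d$ formulas with unbounded fan-in AND and OR gates, we obtain seed length
\[
O(d\log\log n)^{2k+1}\cdot\log(n/\eps).
\]
For constant $k$ and $d$ this is optimal up to the $\log\log n$ factors. Such a bound was known for $k=1$. Both results follow from a new analysis of small-bias distributions with added noise, in which each application of the Cauchy--Schwarz inequality removes one read of every variable.
\end{abstract}

\section{Introduction}

\subsection{Pseudorandomness Beyond Read-Once Models}

A basic goal in pseudorandomness is to find, without unproven assumptions, generators with short seeds for natural models of computation. A generator $G:\zo^r\to\zo^n$ with seed length $r$ is said to \textbf{$\eps$-fool} a function $F:\zo^n\to\zo$ if
\[
\bigl|\E[F(G(U_r))]-\E[F(U_n)]\bigr|\le\eps .
\]
We call $G$ \textbf{explicit} if it can be evaluated in time $\poly(n,r)$.

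Ajtai and Wigderson \cite{aw} built the first nontrivial generator for constant-depth circuits ($\AC^0$), by fixing the inputs a few at a time. Nisan \cite{nis91} achieved polylogarithmic seed length, and a long line of work, including \cite{dett,tx,tal,lyu}, lowered the exponent. For polynomial size and depth $d\ge2$ these papers reach $\tilde O(\log^d n)$.

More is known when each variable is read only once. Gopalan et al.\ \cite{gmrtv} fooled read-once CNFs with seed length $\tilde O(\log(n/\eps))$. Chen, Steinke, and Vadhan \cite{csv} proved a Fourier growth bound for read-once $\AC^0$ and deduced seed length $\tilde O(\log^{d+1}n)$. Doron, Hatami, and Hoza \cite{dhh} improved this to $\tilde O(\log(n/\eps))$ for every constant depth; see also \cite{dmrtv}. For read-once branching programs of polynomial width, Nisan's generator \cite{nis92} handles a known order of the variables. Following work in \cite{bpw,rsv,hlv,chrt}, Forbes and Kelley \cite{fk} handled an unknown order with seed length $O(\log^3n)$. Their result covers read-once formulas of any depth.

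The picture changes when a variable may be read twice. The generator of Impagliazzo, Nisan, and Wigderson \cite{inw} tolerates several passes over the input if they all use the same known order. For a general reading sequence that is known in advance, Gurjar and Volk \cite{gv} obtained seed length $\tilde O(n^{1-1/2^{k-1}})$ for read-$k$ programs of polynomial width, with $k$ constant.\footnote{A further paper, entitled \emph{Improved pseudorandom generators for read-$k$ branching programs}, is cited in \cite{chw}. We have not seen it, and our comparisons do not cover it.} For an unknown sequence one can use the generators of Impagliazzo, Meka, and Zuckerman \cite{imz}. These have seed length $m^{1/2+o(1)}$ for branching programs and formulas of size $m$, and $m^{1/3+o(1)}$ for de Morgan formulas.

Bounded reading has been exploited more successfully at depth two. Servedio and Tan \cite{st}, following \cite{klw}, fool read-$k$ DNFs with seed length $\poly(k,\log(1/\eps))\cdot\log n$. B{\l}asiok et al.\ \cite{bijlsv} fool read-$k$ polynomials over $\mathbb F_2$ with seed length $\poly(k,\log(n/\eps))$. For read-twice $\AC^0$ formulas of larger depth, we know of no generator better than those for all of $\AC^0$.

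In this paper we show that the two main read-once results above extend to any constant number of reads.

\subsection{Our Results}

Throughout, $n\ge4$, $0<\eps\le1/2$, and logarithms are in base two.

\begin{thm}[Main Result]\label{thm:main}
For all $1\le k\le\log n$ and $w\ge2$, there is an explicit generator with seed length
\[
O\!\left(\frac{\log n}{k}\right)^{k}\cdot\log(nw/\eps)\cdot\log(n/\eps)
\]
that $\eps$-fools every oblivious read-$k$ branching program of width $w$ on $n$ inputs, whatever its reading sequence.
\end{thm}

For $w,1/\eps\le\poly(n)$, the seed length is $O(\log^{k+2}n)$ when $k$ is constant. At $k=1$ this is the bound of \cite{fk}. The seed length is $n^{o(1)}$ when $k=o(\log n)$. Since formulas can be simulated by programs of small width, we also get the following.

\begin{cor}\label{cor:formulas}
For every constant $k$, there is an explicit generator with seed length $O(\log^kn\cdot\log^2(n/\eps))$ that $\eps$-fools all read-$k$ formulas of arbitrary depth with arbitrary gates of fan-in two. The formulas may also use AND, OR, and parity gates of unbounded fan-in.
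\end{cor}

In constant depth the seed length is nearly logarithmic.

\begin{thm}[Constant Depth]\label{thm:ac0}
For all $1\le k,d\le\log n$, there is an explicit generator with seed length
\[
O(d\log\log n)^{2k+1}\cdot\log(n/\eps)
\]
that $\eps$-fools every read-$k$, depth-$d$ $\AC^0$ formula on $n$ inputs.
\end{thm}

A depth-$d$ circuit in which every gate and input has fan-out at most $\Delta$ unfolds into a read-$\Delta^d$ formula. Thus all constant-depth circuits of constant fan-out are fooled with seed length $\log(n/\eps)\cdot\poly(\log\log n)$. Theorem~\ref{thm:ac0} is meant for $k\ge2$; we claim no improvement over \cite{dmrtv} for $k=1$.

\subsection{Our Techniques}

Our generators iterate mild pseudorandom restrictions, as in \cite{gmrtv,rsv,csv,fk}. Each round assigns small-bias values to some of the variables. The task is to show that a round preserves the acceptance probability when the remaining variables are truly random. This is the ``bounded independence plus noise'' viewpoint of Haramaty, Lee, and Viola \cite{hlv}.

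Our starting point is the argument of Forbes and Kelley \cite{fk}. They sort the high-degree Fourier characters of a read-once program by the time at which their degree first exceeds a threshold $K$. Each group is a sum of products of two factors. The first is a low-degree polynomial in the variables read so far, and noise makes it small in $L_2$. The second is the rest of the program, which is bounded and can be discarded by Cauchy--Schwarz. What remains is the square of a low-degree polynomial, and this is easy to fool.

For a read-$k$ program we sort the variables by their \emph{last} read. Cut the program at some time, and call a variable finished if it is never read again. The part after the cut does not involve the finished variables, so it can still be discarded. The part before the cut now depends on unfinished variables too. However, it reads each of them at most $k-1$ times. Its square is described by two copies of the program with the same reading sequence, and these can be run side by side. Squaring therefore increases the width but not the number of reads, and we can use induction on $k$. The repeated squaring is in the spirit of Babai, Nisan, and Szegedy \cite{bns}.

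Each step of the induction loses the norm of a projection onto degree $K$, which is $n^{O(K)}$. This loss is acceptable for Theorem~\ref{thm:main} but not for Theorem~\ref{thm:ac0}. We therefore replace the projection by a signed combination of strong noise operators, obtained by Lagrange interpolation in the noise rate. For programs with Fourier growth $b^j$ the loss becomes $b^{O(K)}$. For $\AC^0$ formulas, $b$ is polylogarithmic.

It remains to stop after $O(d\log\log n)$ rounds, and to fill in the last variables from a small-bias space with no noise at all. We run the same induction once more. The quantities that noise used to make small are now Fourier tails of the restricted formula. They are second moments of the same kind as before, so the earlier rounds preserve them, and they are tiny under a truly random restriction. In particular, we need no derandomized switching or shrinkage lemma.

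\subsection{Organization}

Section~\ref{sec:prelim} collects definitions and standard tools. Section~\ref{sec:noise} proves that small bias plus noise fools read-$k$ programs. Section~\ref{sec:gen} describes the generator and proves Theorems~\ref{thm:main} and~\ref{thm:ac0}. Section~\ref{sec:future} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection{Formulas and Branching Programs}

\begin{defn}
A \textbf{formula} is a tree of gates whose leaves are labeled by literals. It is \textbf{read-$k$} if each variable occurs in at most $k$ leaves. A \textbf{depth-$d$ $\AC^0$ formula} has depth at most $d$ and uses AND and OR gates of unbounded fan-in.
\end{defn}

\begin{defn}
An \textbf{oblivious branching program} $P$ of width $w$ on $n$ inputs consists of a \textbf{reading sequence} $\pi_1,\dots,\pi_\ell\in[n]$, maps $\tau_1,\dots,\tau_\ell:[w]\times\zo\to[w]$, a start state, and an accept state. On input $x$, step $t$ changes the current state $s$ to $\tau_t(s,x_{\pi_t})$. We write $P_{t,s}(x)\in\zo$ for the indicator that the state after $t$ steps is $s$. The program computes $P(x)=P_{\ell,s}(x)$, where $s$ is the accept state. It is \textbf{read-$k$} if each $i\in[n]$ occurs at most $k$ times in the reading sequence.
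\end{defn}

The next simulations are standard; compare \cite{bpw,csv}.

\begin{prop}\label{prop:sim}
\begin{enumerate}
\item[(a)] A read-$k$ formula with gates of fan-in two is computed by an oblivious read-$k$ program of width $kn$.
\item[(b)] A read-$k$, depth-$d$ $\AC^0$ formula is computed by an oblivious read-$k$ program $P$ of width $2^d$ in which every $P_{t,s}$ has an $\AC^0$ circuit of depth $d+1$ and size $O(dkn)$.
\end{enumerate}
\end{prop}

\begin{proof}
The program reads the leaves from left to right, and after the last leaf it stores the value of the formula. Before that, its state is indexed by the path from the root to the next leaf.

For (a), put the child with more leaves on the left at each gate. Store the value of the left child of each gate at which the path turns right. There are at most $\log(kn)$ such gates.

For (b), store for each gate on the path the AND or the OR, as appropriate, of its children to the left of the path. There are at most $d$ such bits, each computed by a formula of depth at most $d$. The function $P_{t,s}$ is a conjunction of these bits and their negations.
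\end{proof}

\subsection{Fourier Analysis}

Let $\Sigma=\zo^a$, and let $U$ be uniform on $\Sigma^n$. A function $\Phi:\Sigma^n\to\mathbb R$ has the expansion $\Phi=\sum_{\alpha\in\Sigma^n}\hat\Phi[\alpha]\chi_\alpha$, where $\chi_\alpha(z)=(-1)^{\alpha\cdot z}$. The \textbf{degree} $|\alpha|$ is the number of coordinates $i\in[n]$ with $\alpha_i\ne0$. For $V\subseteq[n]$, we write $|\alpha|_V$ for the number of such coordinates in $V$. Put
\[
L^j(\Phi)=\sum_{|\alpha|=j}|\hat\Phi[\alpha]|,\qquad W^{>K}(\Phi)=\sum_{|\alpha|>K}\hat\Phi[\alpha]^2 .
\]

A random string $Z\in\Sigma^n$ is \textbf{$\delta$-biased} if $|\E\chi_\alpha(Z)|\le\delta$ for all $\alpha\neq0$. Such a string can be sampled explicitly from $O(\log(an/\delta))$ random bits \cite{nn,aghp}. It satisfies
\begin{equation}\label{eq:bias}
\err_Z(\Phi):=\bigl|\E\Phi(Z)-\E\Phi(U)\bigr|\le\delta\sum_{j\ge1}L^j(\Phi).
\end{equation}

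A \textbf{$\theta$-copy} of a symbol $z\in\Sigma$ is obtained by keeping $z$ with probability $\theta$ and otherwise choosing a uniform symbol. The \textbf{noise operator} $N_\theta^V$ averages a function over independent $\theta$-copies of the coordinates in $V$. It multiplies $\chi_\alpha$ by $\theta^{|\alpha|_V}$. We will also use noise operators with a different rate $\theta$ in each coordinate. The \textbf{weight} of a linear combination is the sum of the absolute values of its coefficients.

For Theorem~\ref{thm:ac0} we need the following bounds of Tal, which sharpen those of Linial, Mansour, and Nisan \cite{lmn}. We state them with a slightly weaker exponent than he proves.

\begin{thm}[\cite{tal}]\label{thm:tal}
There is an absolute constant $C$ with the following property. Let $g:\zo^N\to\zo$ have an $\AC^0$ circuit of depth $d$ and size $m\ge2$, and put $b_0=(C\log m)^d$. Then for all $j\ge1$,
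\[
L^j(g)\le b_0^{\,j}\qquad\text{and}\qquad W^{>j-1}(g)\le2\cdot2^{-j/b_0}.
\]
\end{thm}

\subsection{Channels}

\begin{defn}
A \textbf{channel} $C$ from $\Sigma$ to a finite set $\Omega$ assigns to each $z\in\Sigma$ a distribution $C(\cdot\mid z)$ on $\Omega$. Its \textbf{mean} $\bar C$ is the output distribution for uniform $z$.
\begin{itemize}
\item $C$ is \textbf{$\theta$-quiet} if $C(v\mid z)\ge(1-\theta)\bar C(v)$ for all $z$ and $v$.
\item $C$ is \textbf{$\lambda$-contracting} if every $g:\Omega\to\mathbb R$ with $\E_{\bar C}[g]=0$ satisfies
\[
\E_z\Bigl[\bigl(\textstyle\E_{C(\cdot\mid z)}[g]\bigr)^2\Bigr]\le\lambda^2\textstyle\E_{\bar C}[g^2].
\]
\end{itemize}
\end{defn}

A channel that ignores its input has both properties for all parameters. Both properties are preserved when the output is passed through a further channel.

\begin{lem}\label{lem:contract}
Let $(C_i)_{i\in V}$ be $\lambda$-contracting channels, where $\lambda\le1$, and let $g:\Omega^V\to[0,1]$. Define $\psi(z)=\E[g(\omega)]$, where the $\omega_i\sim C_i(\cdot\mid z_i)$ are independent. Then $W^{>K}(\psi)\le\lambda^{2K}$.
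\end{lem}

\begin{proof}
Each $C_i$ acts as an operator from $L_2(\bar C_i)$ to $L_2(\Sigma)$. It fixes constants, and it maps mean-zero functions to mean-zero functions with norm at most $\lambda$. Let $g=\sum_{S\subseteq V}g_S$ be the orthogonal (Efron--Stein) decomposition under $\prod_i\bar C_i$. The tensor product of the operators maps $g_S$ into the span of the characters with support exactly $S$, and the image has norm at most $\lambda^{|S|}\|g_S\|_2$. Finally, $\sum_S\|g_S\|_2^2\le1$.
\end{proof}

\section{Small Bias Plus Noise}\label{sec:noise}

Fix an oblivious read-$k$ program $P$ of width $w$, and an alphabet $\Sigma$. Our induction squares functions repeatedly, so we formulate it for several copies of $P$ run on correlated inputs.

\begin{defn}
A \textbf{test of order $c$} consists of a time $t$, states $s_1,\dots,s_c\in[w]$, and channels $C_1,\dots,C_n$ from $\Sigma$ to $\zo^c$. Given $z\in\Sigma^n$, draw $\omega_i\sim C_i(\cdot\mid z_i)$ independently, and let $\omega^{(h)}\in\zo^n$ consist of the $h$th bits of $\omega_1,\dots,\omega_n$. The test computes the function
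\[
\Phi(z)=\E_\omega\Bigl[\,\prod_{h=1}^cP_{t,s_h}(\omega^{(h)})\Bigr].
\]
We say that $P$ has \textbf{growth $b$ up to order $c$} if $b\ge|\Sigma|$ and every test $\Phi$ of order at most $c$ satisfies $L^j(\Phi)\le b^j$ for all $j\ge1$.
\end{defn}

There are at most $(|\Sigma|n)^j$ characters of degree $j$. Hence every program has growth $|\Sigma|n$ up to every order.

\begin{thm}\label{thm:noise}
Suppose $P$ has growth $b$ up to order $2^kc$. Let $1/(4n)\le\lambda<1$ and $0<\eta\le1$, and put
\[
\kappa=\kappa(b,\lambda)=6+\frac{8\log(33b)}{\log(1/\lambda)} .
\]
Let $\Phi$ be a test of order $c$ whose channels are all $\lambda$-contracting. If $Z$ is $\delta$-biased and
\[
\log(1/\delta)\ge\kappa^k\log(4nw^c/\eta),
\]
then $\err_Z(\Phi)\le\eta$.
\end{thm}

We prove the theorem by induction on the number of reads, not counting the variables that are already hidden behind strong noise. For the rest of the paper, set
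\[
\theta=\frac1{6b}.
\]

\begin{defn}
A \textbf{marked test} is a test in which every coordinate is declared either \textbf{loud} or \textbf{quiet}, such that the channel of every quiet coordinate is $3\theta$-quiet. Its \textbf{rank} is the largest number of times that a loud coordinate is read during the first $t$ steps, where $t$ is the time of the test.
\end{defn}

We need three propositions. The first is the base case.

\begin{prop}\label{prop:base}
Suppose $P$ has growth $b$ up to order $c$. If $\Phi$ is a marked test of order $c$ and rank $0$, and $Z$ is $\delta$-biased, then $\err_Z(\Phi)\le\delta$.
\end{prop}

\begin{proof}
The loud coordinates are not read, so we may assume that all channels are $3\theta$-quiet. Then $C_i'=(C_i-(1-3\theta)\bar C_i)/(3\theta)$ is a channel with mean $\bar C_i$. Applying $C_i$ is the same as applying $C_i'$ to a $3\theta$-copy of the input. Thus $\Phi=N_{3\theta}^{[n]}\Phi'$ for a test $\Phi'$ of order $c$, and $L^j(\Phi)\le(3\theta b)^j=2^{-j}$. Now apply \eqref{eq:bias}.
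\end{proof}

The second proposition supplies a degree cutoff made of strong noise operators.

\begin{prop}\label{prop:interp}
Let $K\ge1$ and $\theta_j=j\theta/K$ for $0\le j\le K$. There are reals $\gamma_0,\dots,\gamma_K$ with $\sum_j|\gamma_j|\le(33b)^K$ such that the numbers $\mu_l=\sum_j\gamma_j\theta_j^{\,l}$ (with $0^0=1$) satisfy
\[
\mu_0=\dots=\mu_K=1,\qquad 0\le\mu_l-\mu_{l+1}\le1\quad\text{for all }l\ge0 .
\]
\end{prop}

\begin{proof}
Let $\gamma_j=\prod_{j'\ne j}(1-\theta_{j'})/(\theta_j-\theta_{j'})$. These are the Lagrange coefficients that recover the value at $1$ of a polynomial of degree at most $K$ from its values at the $\theta_j$. Hence $\mu_l=1$ for $l\le K$. Also
\[
\sum_j|\gamma_j|\le\sum_j\frac{(K/\theta)^K}{j!\,(K-j)!}=\frac{(2K/\theta)^K}{K!}\le(2e/\theta)^K\le(33b)^K .
\]

For $|x|\le1$ we have
\[
\sum_{l\ge0}(\mu_l-\mu_{l+1})x^l=\sum_j\frac{\gamma_j(1-\theta_j)}{1-\theta_jx}=\frac{q(x)}{\prod_j(1-\theta_jx)},
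\]
where $q$ is a polynomial of degree at most $K$. The first $K$ coefficients of the series vanish, so $q(x)$ is a constant multiple of $x^K$. At $x=1$ the middle expression equals $\sum_j\gamma_j=1$. The series is therefore
\[
x^K\prod_j\frac{1-\theta_j}{1-\theta_jx},
\]
whose coefficients are nonnegative and sum to $1$.
\end{proof}

The third proposition is the inductive step. It uses the following operation on channels.

\begin{defn}
Consider a marked test of order $c$ and a set $V$ of its loud coordinates. A \textbf{doubling at $V$} defines new channels into $\zo^{2c}$, with new marks, as follows.
\begin{itemize}
\item For $i\notin V$, draw one output of $C_i$ and write it twice. The mark of $i$ is unchanged.
\item For $i\in V$, fix rates $\theta_i',\theta_i''\in[0,\theta]$. Independently draw a $\theta_i'$-copy and a $\theta_i''$-copy of the input, pass each through $C_i$ independently, and write the two outputs. Mark $i$ quiet.
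\end{itemize}
\end{defn}

These marks are legal. For $i\notin V$, we have only processed the output of $C_i$. For $i\in V$, any given pair of copies has probability at least $(1-\theta)^2/|\Sigma|^2$ on every input. On a uniform input it has probability at most $(1+\theta^2|\Sigma|)/|\Sigma|^2$. The ratio is at least $1-3\theta$, since $\theta|\Sigma|\le1$. So the channel producing the pair of copies is $3\theta$-quiet, and it remains so after $C_i$ is applied.

\begin{prop}\label{prop:step}
Suppose $P$ has growth $b$ up to order $c$. Let $\Phi$ be a marked test of order $c$ and rank at most $r$, where $r\ge1$, and let $K\ge1$. There is a family of at most $nw^c$ nonnegative functions $\Gamma$ on $\Sigma^n$ with the following properties. Each $\Gamma$ comes with a set $V$ of loud coordinates, a time $t'$, and states $s'\in[w]^c$.
\begin{enumerate}
\item[(a)] For every $\delta$-biased $Z$,
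\[
\err_Z(\Phi)\le(33b)^K\delta+\sum_\Gamma\sqrt{\E\Gamma(Z)} .
\]
\item[(b)] Each $\Gamma$ is a linear combination, of weight at most $(33b)^{4K}$, of marked tests of order $2c$ and rank at most $r-1$. These tests have time $t'$ and states $(s',s')$, and their channels are doublings at $V$ of the channels of $\Phi$.
\item[(c)] Let $\bar V=[n]\setminus V$. For $\omega_{\bar V}\in(\zo^c)^{\bar V}$, define
\[
\psi_{\omega_{\bar V}}(z_V)=\E_{\omega_V}\Bigl[\,\prod_{h=1}^cP_{t',s'_h}(\omega^{(h)})\Bigr],
\]
where $\omega_i\sim C_i(\cdot\mid z_i)$ for $i\in V$. Then $\E\Gamma(U)\le\E_{\omega_{\bar V}}\bigl[W^{>K}(\psi_{\omega_{\bar V}})\bigr]$, where the $\omega_i\sim\bar C_i$, $i\in\bar V$, are independent.
\end{enumerate}
The sets $V$, the times $t'$, the states $s'$, and the rates and coefficients in (b) depend on $\Phi$ only through its order, time, and marks.
\end{prop}

\begin{proof}
Let $t$ and $s_1,\dots,s_c$ be the time and states of $\Phi$. List the loud coordinates that are read during the first $t$ steps as $i_1,\dots,i_m$, in the order of their last reads during those steps. Let $t_1<\dots<t_m$ be the times of these last reads, and let $V_u=\{i_1,\dots,i_u\}$. With the coefficients of Proposition~\ref{prop:interp}, define
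\[
\cL_u=\sum_{j=0}^K\gamma_jN_{\theta_j}^{V_u},\qquad\cR_u=\cL_{u-1}-\cL_u .
\]
Since $\cL_0$ is the identity,
\begin{equation}\label{eq:telescope}
\Phi=\cL_m\Phi+\sum_{u=1}^m\cR_u\Phi .
\end{equation}

Each $N_{\theta_j}^{V_m}\Phi$ is a test whose channels in $V_m$ are $\theta$-quiet. Marking those coordinates quiet gives a marked test of rank $0$. By Proposition~\ref{prop:base},
\begin{equation}\label{eq:low}
\err_Z(\cL_m\Phi)\le(33b)^K\delta .
\end{equation}

Now fix $u$, and write $V=V_u$, $t'=t_u$, and $\cR=\cR_u$. The operator $\cR$ acts only on the coordinates in $V$. It multiplies $\chi_\alpha$ by $\mu_{|\alpha|_{V_{u-1}}}-\mu_{|\alpha|_{V_u}}$. By Proposition~\ref{prop:interp},
\begin{equation}\label{eq:multiplier}
\text{this multiplier lies in $[0,1]$, and it is $0$ unless $|\alpha|_V>K$.}
\end{equation}
In particular, $\E(\cR\Phi)(U)=0$.

\medskip\noindent\emph{Proof of (a).}
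We split the computation according to the states $s'\in[w]^c$ of the $c$ copies at time $t'$:
\[
\prod_{h}P_{t,s_h}(\omega^{(h)})=\sum_{s'\in[w]^c}S_{s'}(\omega)\prod_hP_{t',s'_h}(\omega^{(h)}) .
\]
Here $S_{s'}(\omega)\in\zo$ indicates that, for every $h$, steps $t'+1,\dots,t$ lead from $s'_h$ to $s_h$ on input $\omega^{(h)}$. These steps read no coordinate of $V$, so $S_{s'}$ depends only on $\omega_{\bar V}$. Let $\psi^{s'}_{\omega_{\bar V}}$ be the function defined in (c). Averaging over the channels and applying $\cR$ gives
\[
(\cR\Phi)(z)=\sum_{s'}\E_{\omega_{\bar V}}\Bigl[S_{s'}(\omega_{\bar V})\cdot\bigl(\cR\psi^{s'}_{\omega_{\bar V}}\bigr)(z_V)\Bigr],
\]
where $\omega_i\sim C_i(\cdot\mid z_i)$ for $i\in\bar V$. With the same distribution of $\omega_{\bar V}$, define
\[
\Gamma_{u,s'}(z)=\E_{\omega_{\bar V}}\Bigl[\bigl(\cR\psi^{s'}_{\omega_{\bar V}}\bigr)(z_V)^2\Bigr].
\]
By Cauchy--Schwarz,
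\[
\err_Z(\cR\Phi)=|\E(\cR\Phi)(Z)|\le\sum_{s'}\sqrt{\E\Gamma_{u,s'}(Z)} .
\]
Together with \eqref{eq:telescope} and \eqref{eq:low}, this proves (a) for the family $\{\Gamma_{u,s'}\}$.

\medskip\noindent\emph{Proof of (b).}
On the single coordinate $i_u$ we have the identity
\[
I-N_{\theta_j}=\frac{1-\theta_j}{\theta}\,(N_\theta-N_0),
\]
as one checks on characters. Therefore
\[
\cR=\sum_j\gamma_j\,\frac{1-\theta_j}{\theta}\;N_{\theta_j}^{V_{u-1}}\bigl(N_\theta^{\{i_u\}}-N_0^{\{i_u\}}\bigr).
\]
This is a combination of noise operators on $V$ with all rates at most $\theta$. Its weight is at most $(2/\theta)(33b)^K\le(33b)^{2K}$. Expanding the square expresses $\Gamma_{u,s'}$ as a combination, of weight at most $(33b)^{4K}$, of functions
\[
z\mapsto\E_{\omega_{\bar V}}\Bigl[\bigl(N'\psi^{s'}_{\omega_{\bar V}}\bigr)(z_V)\cdot\bigl(N''\psi^{s'}_{\omega_{\bar V}}\bigr)(z_V)\Bigr],
\]
where $N'$ and $N''$ are two such noise operators. The two factors share $\omega_{\bar V}$ and use independent randomness on $V$. This function is therefore the test with time $t'$ and states $(s',s')$ whose channels are the corresponding doubling at $V$.

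Its loud coordinates are the loud coordinates of $\Phi$ outside $V$. Each of them is either not read at all during the first $t$ steps, or is read at some time in $(t',t]$. In both cases it is read at most $r-1$ times during the first $t'$ steps. So the new test has rank at most $r-1$.

\medskip\noindent\emph{Proof of (c).}
For uniform $z$, the string $z_V$ is independent of $\omega_{\bar V}$, and $\omega_{\bar V}$ has distribution $\prod_{i\in\bar V}\bar C_i$. The claim follows from Parseval's identity and \eqref{eq:multiplier}.

The last sentence of the proposition is clear from the construction.
\end{proof}

We record the choice of parameters separately, because it is used twice.

\begin{lem}\label{lem:params}
Let $1/(4n)\le\lambda<1$ and $0<\eta\le1$. Put
\[
M=\log(4nw^c/\eta),\qquad K=\Bigl\lceil\frac{M}{\log(1/\lambda)}\Bigr\rceil,\qquad\eta'=\lambda^{2K}(33b)^{-4K}.
\]
Then $\log(4nw^{2c}/\eta')\le\kappa(b,\lambda)M$. Moreover, if $\delta\le\eta'$, then
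\[
(33b)^K\delta+nw^c\sqrt{2\lambda^{2K}}\le\eta .
\]
\end{lem}

\begin{proof}
Since $M\ge\log(4n)\ge\log(1/\lambda)$, we have $K\le2M/\log(1/\lambda)$. Hence
\[
\log(1/\eta')\le4M+\frac{8M\log(33b)}{\log(1/\lambda)} .
\]
Adding $\log(4nw^{2c})\le2M$ gives the first claim. For the second, $\lambda^K\le2^{-M}=\eta/(4nw^c)$. The two summands are therefore at most $\eta/4$ and $\sqrt2\,\eta/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noise}]
We prove the following statement by induction on $r=0,\dots,k$.
\begin{quote}
Let $c'=2^{k-r}c$ and $0<\eta\le1$, and suppose that $\log(1/\delta)\ge\kappa^r\log(4nw^{c'}/\eta)$. Then $\err_Z(\Phi)\le\eta$ for every marked test $\Phi$ of order $c'$ and rank at most $r$ whose loud channels are $\lambda$-contracting.
\end{quote}
The theorem is the case $r=k$, with every coordinate marked loud.

For $r=0$ we have $\delta\le\eta$, and Proposition~\ref{prop:base} applies.

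For $r\ge1$, take $K$ and $\eta'$ from Lemma~\ref{lem:params} at order $c'$. Then $\log(1/\delta)\ge\kappa^{r-1}\log(4nw^{2c'}/\eta')$, and in particular $\delta\le\eta'$. Apply Proposition~\ref{prop:step}, and consider one of the functions $\Gamma$.

The set $V$ consists of loud coordinates, so part (c) and Lemma~\ref{lem:contract} give $\E\Gamma(U)\le\lambda^{2K}$. A loud channel of a test in part (b) is a loud channel of $\Phi$ with its output written twice, so it is still $\lambda$-contracting. By induction, each of those tests has error at most $\eta'$. Therefore
\[
\E\Gamma(Z)\le\lambda^{2K}+(33b)^{4K}\eta'=2\lambda^{2K}.
\]
Part (a) and Lemma~\ref{lem:params} now give $\err_Z(\Phi)\le\eta$.
\end{proof}

\section{The Pseudorandom Generator}\label{sec:gen}

\subsection{Pseudorandom Restrictions}

Let $\Sigma=\zo^a$ with $a\ge2$, and put $p=2^{-(a-1)}$. We say that a symbol \textbf{assigns} the bit $x$ if it equals $(0,\dots,0,x)$. A uniform symbol assigns some bit with probability $p$, and that bit is then uniform.

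\begin{defn}
Let $Z^1,\dots,Z^R\in\Sigma^n$ be independent $\delta$-biased strings, called \textbf{rounds}. They define a \textbf{restriction} $\rho\in\{0,1,*\}^n$ as follows. If one of $Z^1_i,\dots,Z^R_i$ assigns a bit, then $\rho_i$ is the first bit assigned. Otherwise $\rho_i=*$. For $y\in\zo^n$, we write $\rho\circ y$ for the string obtained by filling the stars of $\rho$ with the corresponding bits of $y$.
\end{defn}

Sampling $\rho$ takes $O(R\log(an/\delta))$ random bits. We write $\rho^*$ for the restriction obtained from uniform rounds. Its coordinates are independent. Each is a star with probability $(1-p)^R$, and otherwise a uniform bit.

\subsection{Read-$k$ Branching Programs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $a=k+1$, so that $p=2^{-k}$. Set
\[
R=\lceil(2/p)\ln(2n/\eps)\rceil,\qquad\eta=\frac{\eps}{2R},\qquad b=2^{k+1}n,\qquad\lambda=\sqrt p .
\]
Every program has growth $b$ up to every order. Since $k\le\log n$, we have $\lambda\ge1/(4n)$ and $\kappa=\kappa(b,\lambda)=O((\log n)/k)$. Choose $\delta$ with $\log(1/\delta)=\lceil\kappa^k\log(4nw/\eta)\rceil$. The generator outputs $\rho\circ0^n$.

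Let $H_r$ be the acceptance probability of $P$ when the first $r$ rounds are applied and the remaining stars are filled with uniform bits. Thus $H_0=\E P(U_n)$. Fix the first $r-1$ rounds, and view this acceptance probability as a function $\Phi$ of $Z^r$. It is a test of order $1$, with two kinds of channel.
\begin{itemize}
\item A coordinate that has already been assigned has a constant channel.
\item For any other coordinate, the channel outputs the bit that the symbol assigns, if there is one, and a uniform bit otherwise. The mean-zero functions on its output are the multiples of $g(v)=(-1)^v$. The conditional expectation of $g$ is $\pm1$ with probability $p$ and $0$ otherwise. So this channel is $\sqrt p$-contracting.
\end{itemize}
If $Z^r$ is replaced by a uniform string, all coordinates that were unassigned after round $r-1$ receive independent uniform bits. Theorem~\ref{thm:noise} therefore gives $|H_r-H_{r-1}|\le\eta$, and so $|H_R-H_0|\le\eps/2$.

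By \eqref{eq:bias}, a given round assigns a bit to a given coordinate with probability at least $p-\delta\ge p/2$. Hence $\rho$ contains a star with probability at most $ne^{-pR/2}\le\eps/2$. It follows that $|\E P(\rho\circ0^n)-H_R|\le\eps/2$, and the total error is at most $\eps$.

Since $\log R=O(\log(n/\eps))$, the seed length is
\[
O\bigl(R\log(an/\delta)\bigr)=O\bigl((2\kappa)^k\log(nw/\eps)\log(n/\eps)\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:formulas}]
Replace each gate of unbounded fan-in by a binary tree of gates. Then apply Proposition~\ref{prop:sim}(a) and Theorem~\ref{thm:main}.
\end{proof}

\subsection{Read-$k$ Formulas of Constant Depth}

Let $P$ be the program given by Proposition~\ref{prop:sim}(b), so that $w=2^d\le n$. We use the alphabet $\zo^3$ for the rounds, so $p=1/4$. We use the alphabet $\zo$ for one final string.

Consider a test of order $c\le4^k\le n^2$ over either alphabet, with deterministic channels. It is a conjunction of $c$ functions $P_{t,s}$, each of whose inputs is a function of at most three bits. So it has a circuit of depth $d+4$ and size $\poly(n)$. A general test is an average of tests with deterministic channels. A character of degree $j$ involves between $j$ and $3j$ bits. By Theorem~\ref{thm:tal}, we can therefore fix $b\ge8$, depending only on $n$ and $d$, with $\log b=O(d\log\log n)$ and the following two properties.
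\begin{enumerate}
\item[(G1)] Over both alphabets, $P$ has growth $b$ up to order $4^k$.
\item[(G2)] Every test $g$ over $\zo$ of order at most $4^k$ with deterministic channels satisfies $W^{>j-1}(g)\le2\cdot2^{-j/b}$ for all $j\ge1$.
\end{enumerate}

Put $\kappa_1=\kappa(b,\sqrt{16/21})$ and $\kappa_2=\kappa(b,1/2)$. Both are $O(\log b)$. Let $R=O(\log b)$ be the least integer with
\[
(3/4)^R\le\frac1{24b} .
\]
Choose $\delta_Y$, $\xi$, and $\delta$ by
\[
\log(1/\delta_Y)=\bigl\lceil\kappa_2^k\log(8nw/\eps)\bigr\rceil,\qquad\xi=\delta_Y/2,\qquad\log(1/\delta)=\bigl\lceil\kappa_1^k\log(4nw^{2^k}R/\xi)\bigr\rceil .
\]
The generator outputs $\rho\circ Y$, where $\rho$ comes from $R$ rounds of bias $\delta$, and $Y\in\zo^n$ is an independent $\delta_Y$-biased string.

We first show that the rounds preserve more than the acceptance probability. They also preserve the probability that several correlated completions of $\rho$ reach prescribed states.

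\begin{lem}\label{lem:rounds}
Let $c\le2^k$, and fix a time $t$ and states $s_1,\dots,s_c$. Let $\nu_1,\dots,\nu_n$ be distributions on $\zo^c$, each giving probability at least $1/8$ to each of the two constant strings. For a restriction $\rho$, define
\[
v(\rho)=\E\Bigl[\,\prod_hP_{t,s_h}(\omega^{(h)})\Bigr],
\]
where $\omega_i=(\rho_i,\dots,\rho_i)$ if $\rho_i\ne*$, and the $\omega_i\sim\nu_i$ are independent otherwise. Then $|\E v(\rho)-\E v(\rho^*)|\le\xi$.
\end{lem}

\begin{proof}
We change the rounds from uniform to $\delta$-biased one at a time, starting with the first. At step $r$, fix the earlier rounds and average over the later ones, which are uniform. The result is a test of order $c$ in the variable $Z^r$.

Coordinates that have already been assigned have constant channels. Let $\Delta$ be the uniform distribution on the two constant strings. For any other coordinate $i$, the channel outputs $(x,\dots,x)$ if the symbol assigns $x$. Otherwise it outputs a sample from a mixture $\nu$ of $\Delta$ and $\nu_i$. Note that $\nu\ge\Delta/4$ pointwise.

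The mean of this channel is $\bar C=\frac14\Delta+\frac34\nu$. If $\E_{\bar C}[g]=0$, then $\E_\nu[g]=-\frac13\E_\Delta[g]$. Hence
\[
\E_z\Bigl[\bigl(\textstyle\E_{C(\cdot\mid z)}[g]\bigr)^2\Bigr]=\tfrac14\E_\Delta[g^2]+\tfrac34\bigl(\E_\nu[g]\bigr)^2\le\tfrac13\E_\Delta[g^2].
\]
On the other hand, $\E_{\bar C}[g^2]\ge(\frac14+\frac3{16})\E_\Delta[g^2]=\frac7{16}\E_\Delta[g^2]$. So the channel is $\sqrt{16/21}$-contracting. By (G1) and Theorem~\ref{thm:noise}, each of the $R$ steps changes the expectation by at most $\xi/R$.
\end{proof}

We now turn to the final string $Y$, to which no noise is added.

\begin{defn}
A marked test over the alphabet $\zo$ is \textbf{simple} if every loud channel is the map $y\mapsto(y,\dots,y)$, and every channel satisfies $C_i(y,\dots,y\mid y)\ge1/4$ for both values of $y$. For such a test $\Phi$ and a restriction $\rho$, the marked test $\Phi_\rho$ is obtained as follows. Whenever $\rho_i\ne*$, replace $C_i$ by the constant channel with output $(\rho_i,\dots,\rho_i)$. Keep all marks unchanged.
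\end{defn}

We note three facts about these tests.
\begin{enumerate}
\item[(S1)] Doubling preserves simplicity. Indeed, two independent noisy copies of a bit $y$ both equal $y$ with probability at least $1/4$.
\item[(S2)] Doubling commutes with passing to $\Phi_\rho$. Indeed, doubling a constant channel just repeats its output.
\item[(S3)] If $\Phi$ is simple and has order at most $2^k$, then $|\E_\rho\E\Phi_\rho(U)-\E_{\rho^*}\E\Phi_{\rho^*}(U)|\le\xi$. This is Lemma~\ref{lem:rounds} with $\nu_i=\bar C_i$.
\end{enumerate}

\begin{lem}\label{lem:final}
Let $0\le r\le k$, $c=2^{k-r}$, and $0<\eta\le1$. Suppose that $\log(1/\delta_Y)\ge\kappa_2^r\log(4nw^c/\eta)$. Then every simple test $\Phi$ of order $c$ and rank at most $r$ satisfies
\[
\E_\rho\bigl[\err_Y(\Phi_\rho)\bigr]\le\eta .
\]
\end{lem}

\begin{proof}
We use induction on $r$. For $r=0$, Proposition~\ref{prop:base} gives $\err_Y(\Phi_\rho)\le\delta_Y\le\eta$ for every $\rho$.

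For $r\ge1$, take $K$ and $\eta'$ from Lemma~\ref{lem:params} with $\lambda=1/2$. Then
\[
\log(1/\delta_Y)\ge\kappa_2^{r-1}\log(4nw^{2c}/\eta'),\qquad 2\xi=\delta_Y\le\eta',\qquad(33b)^{4K}\eta'=4^{-K}.
\]
Apply Proposition~\ref{prop:step} to each $\Phi_\rho$. These tests have the same order, time, and marks for all $\rho$. So the resulting functions $\Gamma_\rho$ are indexed by the same triples $(V,t',s')$. Fix one triple. By part (b), (S1), and (S2), we can write
\[
\Gamma_\rho=\sum_l\beta_l\,(\Phi_l)_\rho,\qquad\sum_l|\beta_l|\le(33b)^{4K},
\]
where the $\Phi_l$ are simple tests of order $2c\le2^k$ and rank at most $r-1$. Neither $\beta_l$ nor $\Phi_l$ depends on $\rho$. Applying the inductive hypothesis and then (S3), we get
\begin{equation}\label{eq:transfer}
\E_\rho\E\Gamma_\rho(Y)\le\E_\rho\E\Gamma_\rho(U)+4^{-K}\le\E_{\rho^*}\E\Gamma_{\rho^*}(U)+\tfrac32\cdot4^{-K}.
\end{equation}

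We bound the remaining expectation using part (c). Under $\rho^*$, the values $\omega_{\bar V}$ are independent of $\rho^*_V$. Fix $\omega_{\bar V}$. Define $g:\zo^V\to\zo$ to be the value of $\prod_hP_{t',s'_h}(\omega^{(h)})$ when $\omega_i=(x_i,\dots,x_i)$ for all $i\in V$. The coordinates in $V$ are loud, so $\psi_{\omega_{\bar V}}(y)=g(\rho^*\circ y)$.

Let $q=(3/4)^R$ be the probability of a star. By the standard formula for the spectrum under a random restriction \cite{lmn,odonnell},
\[
\E_{\rho^*}\bigl[W^{>K}(\psi_{\omega_{\bar V}})\bigr]
=\sum_{S\subseteq V}\hat g[S]^2\Pr[\,S\text{ contains more than $K$ stars}\,]
\le q^K\sum_{S\subseteq V}\binom{|S|}{K}\hat g[S]^2 .
\]
The function $g$ is a test with deterministic channels, so (G2) applies to it. Put $x=2^{-1/b}$, and note that $x/(1-x)=1/(2^{1/b}-1)\le3b/2$. Using $\binom{|S|}K=\sum_{j\le|S|}\binom{j-1}{K-1}$, we obtain
\[
\sum_S\binom{|S|}K\hat g[S]^2=\sum_{j\ge K}\binom{j-1}{K-1}W^{>j-1}(g)\le2\Bigl(\frac{x}{1-x}\Bigr)^K\le2(3b/2)^K .
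\]
Since $q\le1/(24b)$, it follows that $\E_{\rho^*}\E\Gamma_{\rho^*}(U)\le2\cdot16^{-K}\le\frac12\cdot4^{-K}$.

By \eqref{eq:transfer}, $\E_\rho\E\Gamma_\rho(Y)\le2\cdot4^{-K}$. Finally, average part (a) over $\rho$. By concavity of the square root and Lemma~\ref{lem:params},
\[
\E_\rho\bigl[\err_Y(\Phi_\rho)\bigr]\le(33b)^K\delta_Y+nw^c\sqrt{2\cdot4^{-K}}\le\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ac0}]
The program $P$ itself is a simple test of order $1$ and rank at most $k$, with identity channels and every coordinate loud. Lemma~\ref{lem:final}, with $r=k$ and $\eta=\eps/2$, gives
\[
\bigl|\E P(\rho\circ Y)-\E P(\rho\circ U_n)\bigr|\le\eps/2 .
\]
Since $\rho^*\circ U_n$ is uniform, (S3) gives $|\E P(\rho\circ U_n)-\E P(U_n)|\le\xi\le\eps/2$. So the generator has error at most $\eps$.

As $w\le n$ and $\kappa_2\ge2$, we have $\log(1/\delta)=O(\kappa_1^k\kappa_2^k\log(n/\eps))$. The seed length is
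\[
O\bigl(R\log(n/\delta)+\log(n/\delta_Y)\bigr)=O(\log b)^{2k+1}\log(n/\eps)=O(d\log\log n)^{2k+1}\log(n/\eps).\qedhere
\]
\end{proof}

\section{Future Work}\label{sec:future}

We see three directions in which our bounds might be improved.

The first is the dependence on $k$. Each read costs a factor of $O(\log b)$ in Theorem~\ref{thm:noise}, which is why the exponent of $\log n$ in Theorem~\ref{thm:main} grows with $k$. Can read-$k$ programs of polynomial width be fooled with seed length $2^{O(k)}\log^{O(1)}n$? For $\AC^0$ formulas one may hope for seed length $\log(n/\eps)\cdot(\log k+\log\log n)^{O(d)}$. That would interpolate between the read-once case and general circuits.

The second concerns Fourier growth. Read-once programs of constant width have polylogarithmic growth \cite{chrt}. If the same holds for read-$k$ programs of constant width, for constant $k$, then Theorem~\ref{thm:noise} would fool them with seed length $\tilde O(\log^2n)$.

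The third is obliviousness. Our proof relies on the two copies in a square reading the same variable at the same time. In a non-oblivious program the copies may follow different paths, and squaring can double the number of reads. We do not know how to handle this case even for $k=2$.

\end{document}
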